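\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb,booktabs,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}

\title{Sharp $\ell^p\to\ell^q$ Bounds for Discrete Fractional Integrals\\ along the Cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $0<\lambda<1$, we determine all $p$ and $q$ for which the discrete fractional integral $\sum_{n\ge1}n^{-\lambda}f(x-n^3)$ of Stein and Wainger maps $\ell^p(\Z)$ to $\ell^q(\Z)$. This settles the cubic case of a conjecture on $k$th powers that was previously known in full only for $k\le2$. The result holds for all cubic polynomials and for plane curves such as $(n,n^3)$, $(n^2,n^3)$ and $(n,n^4)$. In each case we also prove the $\ell^p$-improving conjecture of Dendrinos, Hughes and Vitturi. We combine a reduction to mean values, similar to one of Anderson, Cook, Hughes and Kumchev, with Davenport's differencing method and polynomial partitioning. As an application, we obtain the conjecture for fourth powers when $\lambda\le5/12$ or $\lambda>1/2$.
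\end{abstract}

\section{Introduction}

This paper concerns the mapping properties of discrete fractional integrals along polynomials of degree $k\ge3$. We start by defining these operators, in a generality that includes curves. Let
\[ \gamma=(P_1,\dots,P_d),\qquad P_j\in\Z[t],\qquad \deg P_j=k_j,\qquad 1\le k_1<\dots<k_d=k. \]
We call $(k_1,\dots,k_d)$ the \emph{type} of $\gamma$ and $D:=k_1+\dots+k_d$ its \emph{total degree}. For $0<\lambda<1$ and finitely supported $f:\Z^d\to\mathbb C$, put
\begin{equation}\label{eq:I}
I_\lambda f(x):=\sum_{n=1}^\infty\frac{f(x-\gamma(n))}{n^\lambda}.
\end{equation}
The basic example is $d=1$ and $\gamma(n)=n^k$.

We write $\|\cdot\|_{p\to q}$ for the operator norm from $\ell^p(\Z^d)$ to $\ell^q(\Z^d)$, where $1\le p,q\le\infty$, and $p'$ for the exponent dual to $p$. We set $[N]=\{1,\dots,N\}$ and $e(z)=e^{2\pi iz}$. The notation $A\lesssim B$ means that $|A|\le CB$, where $C$ may depend on $\gamma$ and on the exponents, but not on $N$ or on the sets and functions under consideration. A statement containing $\eps$ is asserted for every $\eps>0$, with constants depending on $\eps$.

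If $\|I_\lambda\|_{p\to q}$ is finite, then
\begin{equation}\label{eq:range}
\frac1p-\frac1q\ge\frac{1-\lambda}D,\qquad \frac1q<\lambda,\qquad \frac1p>1-\lambda.
\end{equation}
Indeed, if $f$ is the indicator function of $\prod_j[-CN^{k_j},CN^{k_j}]$ with $C$ large, then $I_\lambda f\ge N^{1-\lambda}$ at $N^D$ or more points, which forces the first condition. The other two follow on applying $I_\lambda$ and its adjoint to a point mass. The expectation is that there is no further obstruction.

\begin{conj}
The operator $I_\lambda$ is bounded from $\ell^p(\Z^d)$ to $\ell^q(\Z^d)$ whenever \eqref{eq:range} holds.
\end{conj}

The problem goes back to Stein and Wainger \cite{SW1,SW2}. The Conjecture is stated for $k$th powers by Pierce \cite[Conjecture~1]{Pierce}, for monomial curves by Kim \cite[Conjecture~1]{Kim}, and for polynomials by Han, Kova\v c, Lacey, Madrid and Yang \cite[Conjecture~1.5]{HKLMY}. For the squares and the parabola it was proved through the work of Stein and Wainger, Oberlin \cite{Oberlin}, and Ionescu and Wainger \cite{IW}. For the cubes, Pierce \cite{Pierce} obtained estimates with equality in the first condition of \eqref{eq:range} when $\lambda>4/5$ (see also \cite[\S2.1]{Kim}, which corrects an interpolation lemma in that paper). At the other end, an inequality of Dendrinos, Hughes and Vitturi \cite[Theorem~1]{DHV} covers $\lambda\le1/3$. We know of no polynomial of degree $k\ge3$ for which the Conjecture had been proved for all $\lambda$. We prove the following.

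\begin{thm}\label{thm:main}
Let $\gamma$ be a cubic polynomial, or a plane curve of type $(1,3)$, $(2,3)$ or $(1,4)$, and let $0<\lambda<1$. Then $I_\lambda$ is bounded from $\ell^p(\Z^d)$ to $\ell^q(\Z^d)$ if and only if \eqref{eq:range} holds.
\end{thm}

The theorem extends to integer-valued polynomials: multiply $\gamma$ by a common denominator $m$ of its coefficients and restrict to $m\Z^d$.

It is worth comparing Theorem~\ref{thm:main} with what the theory of Waring's problem can supply. Under Hypothesis $K^*$, which is open for every $k\ge3$, the Fourier multiplier method gives the Conjecture for $k$th powers when $\lambda>1/2$ and the first inequality in \eqref{eq:range} is strict (see \cite{Pierce}). Theorem~\ref{thm:main} is unconditional, includes the case of equality, and has no restriction on $\lambda$.

The main step in the proof is a sharp estimate for the averages
\[ A_Nf(x):=\frac1N\sum_{n\in[N]}f(x-\gamma(n)). \]

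\begin{thm}[Improving Inequality]\label{thm:improving}
Let $\gamma$ be as in Theorem~\ref{thm:main}. If $1\le p\le q\le\infty$, then
\begin{equation}\label{eq:DHV}
\|A_N\|_{p\to q}\lesssim N^\eps\big(N^{-D(1/p-1/q)}+N^{-1/p}+N^{-1/q'}\big).
\end{equation}
If $0<D(1/p-1/q)<\min\{1/p,1/q'\}$, then
\begin{equation}\label{eq:sharp}
\|A_N\|_{p\to q}\lesssim N^{-D(1/p-1/q)}.
\end{equation}
\end{thm}

Inequality \eqref{eq:DHV} is Conjecture~1 of \cite{DHV} for these curves. All three terms are necessary, so \eqref{eq:sharp} holds in no larger open set of exponents. This answers the cubic case of a question in \cite{HKLMY}. For the cubes and $q=p'$, we obtain \eqref{eq:sharp} for $5/3<p\le2$. The range in \cite{HKLMY} is $24/13<p\le 2$, and Vaughan's eighth moment estimate \cite{Vcubes} gives $16/9\le p\le 2$. For $(n^2,n^3)$ our range is $9/5<p\le2$, while the optimal mean value theorem recently proved by Wooley \cite{W26} gives $20/11<p\le2$. The quadratic cases of Theorem~\ref{thm:improving} are treated in \cite{DDL,DHV,HKLMY}, and \cite{Hughes} contains further partial results for curves.

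Our approach resembles, and in Lemma~\ref{lem:vinogradov} follows, the work of Anderson, Cook, Hughes and Kumchev \cite[\S3.1]{ACHK} on $k$-spherical maximal functions. They bound an operator by a mean value in the top frequency alone. They then use the Cauchy--Schwarz inequality to insert the equations of lower degree that this mean value lacks, paying only the number of values that the inserted forms can take. We apply a similar device to mean values weighted by $|\widehat{\one_F}|^2$, where $F$ is the set on which $A_N$ is tested. Two further ingredients make the outcome sharp:
\begin{itemize}
\item We insert the linear equation while keeping track of membership in $F$, which makes the diagonal term much smaller than in Weyl differencing. This is Davenport's method \cite{Davenport} (see also \cite[Chapter~6]{Vaughan}), which Kawada and Wooley \cite{KW} applied to exceptional sets in Waring's problem. For $\gamma(n)=n^k$, Lemma~\ref{lem:davenport} below is essentially Davenport's estimate. It does not seem to have been applied to \eqref{eq:I} before.
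\item For type $(2,3)$, we first partition $F$ by the method of Guth and Katz \cite{GK}. This confines the differences to small cells and lowers the cost of the linear equation.
\end{itemize}

As an application of the same estimates, we obtain partial results in higher degree. For $k\ge4$, define
\begin{equation}\label{eq:r0}
r_0(k):=\min_{3\le l\le k}\frac{(k-l)(k^2+k)+2^{l-1}}{k-l+1}.
\end{equation}
Every term in this minimum is at least $2k$.

\begin{thm}\label{thm:higher}
Let $k\ge4$.
\begin{itemize}
\item[(a)] If $\gamma$ is a polynomial of degree $k$, then the Conjecture holds for $0<\lambda\le5/12$. If $k=4$, it also holds for $1/2<\lambda<1$.
\item[(b)] If $\gamma(n)=n^k$ or $\gamma(n)=(n,n^k)$, then \eqref{eq:sharp} holds when $q=p'$ and $0\le1/p-1/p'<1/(r_0(k)+d-1)$.
\end{itemize}
\end{thm}

We do not settle the Conjecture for $k$th powers with $k\ge4$. For fourth powers, what remains is the interval $5/12<\lambda\le1/2$. Table~\ref{table} compares our exponents with earlier ones. Its row marked ``Waring'' lists the bounds for the number of variables in the asymptotic formula in Waring's problem, as tabulated in \cite{ACHK}; the mean values behind those bounds give \eqref{eq:sharp} by the Hausdorff--Young inequality. For large $k$, those mean values give more than part~(b) does.

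\begin{table}[!htb]
\centering
\begin{tabular}{lcccccccc}
\toprule
$k$ & 3&4&5&6&7&8&9&10\\
\midrule
Conjectured & 5&7&9&11&13&15&17&19\\
Theorems \ref{thm:improving} and \ref{thm:higher} & 5&8&16&29&43&58&76&95\\
Waring \cite{B17,Vcubes} & 8&15&23&34&47&61&78&97\\
Han et al.\ \cite{HKLMY} & 12&20&30&42&56&72&90&110\\
\bottomrule
\end{tabular}
\caption{Integers $r$ such that \eqref{eq:sharp} holds for $\gamma(n)=n^k$, $q=p'$ and $0\le1/p-1/p'<1/r$.}
\label{table}
\end{table}

In Section~\ref{sec:outline}, we state four propositions and deduce the theorems from them. Section~\ref{sec:incidence} proves the first two, which are estimates for $A_N$ with a loss of $N^\eps$. In Section~\ref{sec:major}, we remove that loss by the circle method. Section~\ref{sec:sum} passes from the averages to the fractional integrals.

\section{Outline of the Proof}\label{sec:outline}

We identify a pair of exponents with the point $(1/p,1/q)$. Since $\gamma$ takes each value at most $k$ times, we have the trivial bounds
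\begin{equation}\label{eq:trivial}
\|A_N\|_{p\to p}\le1,\qquad \|A_N\|_{1\to\infty}\le k/N.
\end{equation}
The three terms in \eqref{eq:DHV} agree at the point $V=\big(\frac D{2D-1},\frac{D-1}{2D-1}\big)$. Our first proposition is the estimate at that point, and the second is its substitute in higher degree.

\begin{pro}\label{pro:critical}
If $\gamma$ is as in Theorem~\ref{thm:main} and $p=2-1/D$, then $\|A_N\|_{p\to p'}\lesssim N^{-1/p+\eps}$.
\end{pro}

\begin{pro}\label{pro:higher}
Let $k\ge4$. If $\gamma$ is a polynomial of degree $k$, then
\begin{equation}\label{eq:quartic}
\|A_N\|_{12/7\to12/5}\lesssim N^{-7/12+\eps}\qquad\text{and}\qquad\|A_N\|_{2\to8/3}\lesssim N^{-1/2+\eps}.
\end{equation}
If $\gamma(n)=n^k$ or $(n,n^k)$, $r=r_0(k)+d-1$ and $1/p-1/p'=1/r$, then
\begin{equation}\label{eq:monomial}
\|A_N\|_{p\to p'}\lesssim N^{-D/r+\eps}.
\end{equation}
\end{pro}

The factor $N^\eps$ has to be removed before we can treat equality in \eqref{eq:range}. This is done in Section~\ref{sec:major}, where we prove the next result.

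\begin{pro}\label{pro:removal}
Let $k\ge3$, $p_0\le2\le q_0$ and $1/p_0-1/q_0=1/r$, where $kd+1\le r<\infty$. If $\|A_N\|_{p_0\to q_0}\lesssim N^{-D/r+\eps}$, then \eqref{eq:sharp} holds in the interior of the triangle with vertices $(0,0)$, $(1,1)$ and $(1/p_0,1/q_0)$.
\end{pro}

Theorem~\ref{thm:improving} now follows. The point $V$ divides the triangle $p\le q$ into three smaller triangles. At the vertices of each of them, \eqref{eq:trivial} and Proposition~\ref{pro:critical} bound $A_N$ by one and the same term of \eqref{eq:DHV}, so the Riesz--Thorin theorem gives \eqref{eq:DHV}. For the types $(3)$, $(1,3)$, $(2,3)$, $(1,4)$, we have $2D-1=5,7,9,9$ and $kd+1=4,7,7,9$, respectively. Hence Proposition~\ref{pro:removal} applies at $V$ with $r=2D-1$, and it gives \eqref{eq:sharp} in the stated range. In the same way, Theorem~\ref{thm:higher}(b) follows from \eqref{eq:monomial}, because $r_0(k)\ge2k$.

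We turn to the fractional integrals. A dyadic decomposition shows that
\begin{equation}\label{eq:dyadic}
|I_\lambda f|\lesssim\sum_{N=2^j}N^{1-\lambda}A_N|f|.
\end{equation}
When the first condition in \eqref{eq:range} is an equality, the bounds that \eqref{eq:sharp} gives for these terms are not summable. The last proposition, proved in Section~\ref{sec:sum}, deals with this.

\begin{pro}\label{pro:sum}
Suppose that \eqref{eq:sharp} holds at every point of an open set $\Omega\subset\{0<1/q<1/p<1\}$. Then $I_\lambda$ is bounded at every point of $\Omega$ with $1/p-1/q=(1-\lambda)/D$.
\end{pro}

We can now prove Theorem~\ref{thm:main}. Let $p,q$ satisfy \eqref{eq:range}, and put $\lambda_0=(D-1)/(2D-1)$, so that $V=(1-\lambda_0,\lambda_0)$.

Suppose first that $\lambda\le\lambda_0$. Choose $b$ with $\max\{1/q,1-1/p\}<b<\lambda$. Interpolation between $V$ and $(1,0)$ shows that $A_N$ has norm $\lesssim N^{b-1+\eps}$ at the point $(1-b,b)$. The $\ell^p$ spaces are nested, so the same bound holds for $\|A_N\|_{p\to q}$. Since $b<\lambda$, the series \eqref{eq:dyadic} converges in norm.

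Suppose next that $\lambda>\lambda_0$, and write $\kappa=(1-\lambda)/D$. Then the interval $(1-\lambda,\lambda+\kappa)$ is nonempty. By \eqref{eq:range}, it meets the interval $[1/q+\kappa,1/p]$; let $a$ be a common point. We have
\begin{equation}\label{eq:inside}
0<D\kappa<\min\{a,\,1-(a-\kappa)\},
\end{equation}
so $(a,a-\kappa)$ lies in the open set where Theorem~\ref{thm:improving} gives \eqref{eq:sharp}. By Proposition~\ref{pro:sum}, $I_\lambda$ is bounded at this point. Since $a\le1/p$ and $a-\kappa\ge1/q$, it is also bounded from $\ell^p$ to $\ell^q$. This proves Theorem~\ref{thm:main}.

For Theorem~\ref{thm:higher}(a), the case $\lambda\le5/12$ follows by the first argument, with the point $(7/12,5/12)$ of \eqref{eq:quartic} in place of $V$. When $k=4$, we apply Proposition~\ref{pro:removal} with $r=8$ to the second bound in \eqref{eq:quartic} and to its dual. By convexity, \eqref{eq:sharp} holds in the interior of the trapezoid with vertices $(0,0)$, $(1/2,3/8)$, $(5/8,1/2)$ and $(1,1)$, that is, when
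\[ 0<4(1/p-1/q)<\min\{1/p,\,1/q',\,1/2\}. \]
If $\lambda>1/2$, then $\lambda>\lambda_0=3/7$ and $4\kappa<1/2$. By \eqref{eq:inside}, the point $(a,a-\kappa)$ lies in this trapezoid, and the second argument applies.

\section{Incidence Analysis}\label{sec:incidence}

We test $A_N$ on indicator functions. For finite nonempty sets $E,F\subset\Z^d$, put
\[ T=T_\gamma(E,F):=\#\{(x,n)\in E\times[N]:x+\gamma(n)\in F\},\qquad X:=(|E||F|)^{1/2},\qquad \delta=\delta(E,F):=\frac T{NX}. \]
Then $\langle A_N\one_E,\one_F\rangle=\delta X$ and $0\le\delta\le1$. Our task is to bound $X$ from below in terms of $\delta$. Since $T_\gamma(E,F)=T_{-\gamma}(F,E)$, we may exchange the two sets when convenient.

We call $\gamma$ \emph{normalized} if the derivatives $P_j^{(i)}$, $1\le i\le k_j$, have no zeros in $[1,\infty)$. Monomial curves are normalized, and any curve becomes normalized after a shift of its parameter.

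\subsection{Inserting the linear equation}

In this subsection and the next, $\gamma$ has type $(k)$ or $(1,k)$, with $k\ge3$. When $d=2$, the \emph{fibres} of $F$ are the sets $F_u=\{v:(u,v)\in F\}$. When $d=1$, we regard $F$ as a single fibre. Let $\mu(F)$ be the size of the largest fibre, and put
\[ Y=Y(E,F):=(\mu(E)\mu(F))^{1/2}. \]

\begin{lemma}\label{lem:davenport}
If $\gamma$ is normalized, $3\le l\le k$ and $\delta^2N\ge5$, then
\[ \min\{\mu(E),\mu(F)\}\gtrsim\delta^{2^{l-1}}N^{l-\eps}. \]
\end{lemma}

\begin{proof}
By symmetry, it suffices to consider $\mu(F)$. Let $\phi(z)$ be the proportion of $y\in F$ with $y+z\in F$; this is an even function of $z$. Write $\Delta_h\gamma(n)=\gamma(n+h)-\gamma(n)$ and $\Delta_{\mathbf h}=\Delta_{h_1}\cdots\Delta_{h_j}$, and define
\[ U_j:=N^{-j}\sum_{\mathbf h\in[N]^j}\sum_{n\in[N]}\phi(\Delta_{\mathbf h}\gamma(n)). \]
By the Cauchy--Schwarz inequality,
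\begin{equation}\label{eq:meanvalue}
T^2\le|E|\sum_{x\in\Z^d}\Big(\sum_{n\in[N]}\one_F(x+\gamma(n))\Big)^2=|E||F|\sum_{m,n\in[N]}\phi(\gamma(m)-\gamma(n))\le X^2(N+2NU_1).
\end{equation}
Thus $U_1\ge(\delta^2N-1)/2$, so that $U_1\ge2$ and $U_1\gtrsim\delta^2N$.

Let $R(y,\mathbf h)$ be the number of $n\in[N]$ with $y+\Delta_{\mathbf h}\gamma(n)\in F$. Then $U_j$ is the average of $R$ over $F\times[N]^j$. For fixed $\mathbf h$, $n$ and $h$, the number of $y$ such that $y+\Delta_{\mathbf h}\gamma(n)$ and $y+\Delta_{\mathbf h}\gamma(n+h)$ both lie in $F$ is $|F|\phi(\Delta_h\Delta_{\mathbf h}\gamma(n))$. Hence the average of $R(R-1)$ is at most $2NU_{j+1}$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:recursion}
U_j^2\le U_j+2NU_{j+1}.
\end{equation}
In particular, $U_{j+1}\ge U_j^2/(4N)$ whenever $U_j\ge2$.

Now let $2\le j\le k-1$. If $d=2$, the first coordinate of $\Delta_{\mathbf h}\gamma(n)$ vanishes. In either case, the last coordinate is an integer of size $O(N^k)$ that is divisible by $h_1\cdots h_j$. It is nonzero, because it is a $j$-fold integral of $P_d^{(j)}$, which has constant sign on $[1,\infty)$. For fixed $\mathbf h$ it is a polynomial in $n$ of degree $k-j\ge1$. By the divisor bound, each value is therefore attained by $O(N^\eps)$ pairs $(\mathbf h,n)$. The sum of $\phi$ along the last coordinate axis equals $|F|^{-1}\sum_u|F_u|^2\le\mu(F)$, and so
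\begin{equation}\label{eq:divisor}
U_j\lesssim N^{-j+\eps}\mu(F)\qquad(2\le j\le k-1).
\end{equation}

Let $j$ be the largest integer in $[2,l-1]$ such that $U_1,\dots,U_{j-1}\ge2$. Iterating \eqref{eq:recursion} gives $U_j\gtrsim\delta^{2^j}N$, and then \eqref{eq:divisor} gives $\mu(F)\gtrsim\delta^{2^j}N^{j+1-\eps}$. If $j=l-1$, we are done. Otherwise $U_j<2$, so $\delta^{2^j}N\lesssim1$. Since $\delta\le1$, it follows that
\[ \delta^{2^{l-1}}N^l=\delta^{2^j}N^{j+1}\prod_{i=j}^{l-2}\big(\delta^{2^i}N\big)\lesssim\delta^{2^j}N^{j+1}, \]
and the lemma holds in this case too.
\end{proof}

\begin{remark}
The sum over $x$ in \eqref{eq:meanvalue} is the mean square of the Weyl sum of $\gamma$ against the weight $|\widehat{\one_F}|^2$. The step from $U_1$ to $U_2$ doubles the number of variables and imposes the equation $n_1-n_2=n_3-n_4$, at the cost of a factor $N$, as in the case $l=1$ of \cite[Lemma~3.2]{ACHK}. Differencing the Weyl sum alone would replace the diagonal term $U_j$ in \eqref{eq:recursion} by $N$. We would then need $\delta$ to exceed $N^{-1/4}$ instead of $N^{-1/2}$.
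\end{remark}

When $d=2$, we also need to know that there are many fibres.

\begin{lemma}\label{lem:fibres}
If $\delta>0$, there are nonempty sets $E'\subseteq E$ and $F'\subseteq F$ such that
\[ \delta(E',F')\ge\delta/2\qquad\text{and}\qquad X\gtrsim(\delta N)^{d-1}Y(E',F'). \]
\end{lemma}

\begin{proof}
If $d=1$, take $E'=E$ and $F'=F$. If $d=2$, put $M=4X^2/T=4X/(\delta N)$, and remove from $E$ and $F$ all fibres with more than $M$ elements. We remove at most $|F|/M$ fibres of $F$. Since $P_1$ is linear, for each $x\in E$ and each fibre there is at most one $n$ for which $x+\gamma(n)$ lies in that fibre. The removed part of $F$ thus accounts for at most $|E||F|/M=T/4$ of the pairs counted by $T$. The same is true of the removed part of $E$. The remaining sets satisfy $T_\gamma(E',F')\ge T/2$ and $Y(E',F')\le M$.
\end{proof}

\subsection{Mean value estimates}

The next lemma is needed only for \eqref{eq:monomial}. Its proof follows \cite[\S3]{ACHK} closely, and inserts all the equations of degree at most $k-2$.

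\begin{lemma}\label{lem:vinogradov}
If $\gamma(n)=n^k$ or $(n,n^k)$, then $Y\gtrsim N^{-\eps}\min\big\{\delta^{2k}N^k,\ \delta^{k^2+k}N^{k+1}\big\}$.
\end{lemma}

\begin{proof}
Put
\[ S^*(\theta):=\sup_{\xi\in\T}\Big|\sum_{n\in[N]}e(\theta n^k+\xi n)\Big|,\qquad w_F(\theta):=\sum_u\Big|\sum_{v\in F_u}e(\theta v)\Big|^2,\qquad w:=(w_Ew_F)^{1/2}. \]
We express $T$ as an integral over $\T^d$ by orthogonality. If $d=2$, we then apply the Cauchy--Schwarz inequality and Parseval's identity in the linear frequency. This gives $T\le\int_\T S^*w$. We have $\int_\T w_F=|F|$ and $w_F\le\mu(F)|F|$, and likewise for $E$. Hence $\int_\T w\le X$ and $w\le XY$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\int_{\mathfrak B}S^*w\le X\Big(Y\int_{\mathfrak B}(S^*)^s\Big)^{1/s}
\end{equation}
for every measurable $\mathfrak B\subseteq\T$ and every $s\ge1$.

Let $\mathfrak M$ be the union of the arcs $|m\theta-a|\le(4kN^{k-1})^{-1}$ with $1\le a\le m\le N$ and $(a,m)=1$, and let $\mathfrak m=\T\setminus\mathfrak M$. On such an arc, the approximation of Br\"udern and Robert \cite[Theorem~3]{BR}, in the form given in \cite[Lemma~4.1 and (4.2)]{ACHK}, yields
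\[ S^*(\theta)\lesssim N^{1+\eps}\big(m+N^k|m\theta-a|\big)^{-1/k}+m^{1-1/k+\eps}. \]
The first term dominates, because $m+N^k|m\theta-a|\le2N$. Therefore
\begin{equation}\label{eq:majormean}
\int_{\mathfrak M}(S^*)^{2k}\lesssim N^{2k+\eps}\sum_{m\le N}m^{-1}N^{-k}\lesssim N^{k+2\eps}.
\end{equation}

On the minor arcs, let $t=k(k+1)/2$. Expand the $t$th power of the sum defining $S^*$, and collect terms according to the values of $n_1^j+\dots+n_t^j$ for $1\le j\le k-2$. There are $O(N^{(k-1)(k-2)/2})$ groups, and the factor involving $\xi$ is constant on each. By the Cauchy--Schwarz inequality and Parseval's identity, $S^*(\theta)^{2t}\lesssim N^{(k-1)(k-2)/2}J(\theta)$, where
\[ J(\theta):=\int_{\T^{k-2}}\Big|\sum_{n\in[N]}e(\theta n^k+\xi_{k-2}n^{k-2}+\dots+\xi_1n)\Big|^{2t}d\boldsymbol\xi. \]
Lemma~3.5 of \cite{ACHK}, which rests on the work of Wooley \cite{W12} and of Bourgain, Demeter and Guth \cite{BDG}, states that $\int_{\mathfrak m}J\lesssim N^{2t-k(k-1)/2-2+\eps}$. Hence
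\begin{equation}\label{eq:minormean}
\int_{\mathfrak m}(S^*)^{2t}\lesssim N^{2t-k-1+\eps}.
\end{equation}
Combining \eqref{eq:holder}--\eqref{eq:minormean}, we find that
\[ \delta\lesssim N^\eps\Big((YN^{-k})^{1/(2k)}+(YN^{-k-1})^{1/(k^2+k)}\Big), \]
which proves the lemma.
\end{proof}

\subsection{Curves of type $(2,3)$}

We use two results from incidence geometry. The Szemer\'edi--Trotter theorem \cite{ST} states that $m$ points and $m$ lines in $\mathbb R^2$ have $O(m^{4/3})$ incidences. The partitioning theorem of Guth and Katz \cite[Theorem~4.1]{GK} states that, for every finite $F\subset\mathbb R^2$ and every $\rho\ge1$, there is a nonzero polynomial $Q$ of degree at most $\rho$ such that each connected component of $\{Q\ne0\}$ contains $O(|F|/\rho^2)$ points of $F$. We call these components \emph{cells}. The passage to consecutive points below is familiar from Sz\'ekely's proof of the Szemer\'edi--Trotter theorem \cite{Szekely} and from work on sumsets of convex sets, such as \cite{HRR}.

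\begin{lemma}\label{lem:partition}
If $\gamma$ is normalized of type $(2,3)$ and $\delta^2N\ge100$, then $X\gtrsim\delta^9N^5$.
\end{lemma}

\begin{proof}
We may assume that $|E|\ge|F|$. Put $\alpha=T/|E|$, $\beta=T/|F|$ and $\Lambda=\delta^2N=\alpha\beta/N$. Since $\beta\le N$, we have $100\le\Lambda\le\alpha\le\beta$. Since $\gamma$ is injective on $[N]$, we have $T\le|E||F|$, and so $\alpha^2\le\alpha\beta\le T$. Let $Q$ be a partitioning polynomial for $F$ with $\rho=\alpha/100$.

Call $x\in E$ \emph{exceptional} if $Q(x+\gamma(t))$ vanishes identically in $t$. The Zariski closure $\Gamma$ of $\gamma(\mathbb R)$ is an irreducible curve of degree at most $3$, and it is not a line. Its translates are distinct, since invariance under a nonzero translation would give infinitely many collinear points on $\Gamma$. Hence there are at most $\rho$ exceptional $x$, and any two of the corresponding curves $x+\Gamma$ meet in at most $9$ points. If $y\in F$ lies on $\nu$ of these curves, we use $\nu\le1+\binom\nu2$. Summing over $y$, we see that the exceptional $x$ contribute at most $|F|+9\rho^2/2\le T/10$ to $T$.

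Suppose that $x$ is not exceptional, and let $n_1<n_2<\cdots$ be the integers $n\in[N]$ with $x+\gamma(n)\in F$. The polynomial $Q(x+\gamma(t))$ has at most $3\rho$ zeros, so at most $6\rho$ of the intervals $[n_i,n_{i+1}]$ contain a zero. At most $\rho$ of them are longer than $H:=N/\rho$. For each remaining interval, put $h=n_{i+1}-n_i\le H$ and $y=x+\gamma(n_i)$. Then $y$ and $y+\Delta_h\gamma(n_i)$ are points of $F$ in the same cell. The pair $(y,n_i)$ determines $x$, so summation over $x$ gives
\begin{equation}\label{eq:links}
\sum_{\text{cells }C}\ \sum_{1\le h\le H}T_{\Delta_h\gamma}(F\cap C,F\cap C)\ge\frac{9T}{10}-(7\rho+1)|E|\ge\frac T2.
\end{equation}

The curve $\Delta_h\gamma$ has type $(1,2)$, so $\Delta_h\gamma(n)=L(n,n^2)+b$ for an invertible linear map $L$ and a vector $b$. Suppose that $y'-y=\Delta_h\gamma(n)$, and write $(u,v)=L^{-1}y$ and $(u',v')=L^{-1}(y'-b)$. Then $n=u'-u$ and
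\[ v'-u'^2=-2uu'+(u^2+v). \]
Thus the point $(u',v'-u'^2)$ lies on the line with slope $-2u$ and intercept $u^2+v$. Distinct $y'$ give distinct points, and distinct $y$ give distinct lines. By the Szemer\'edi--Trotter theorem, each term on the left of \eqref{eq:links} is $O(|F\cap C|^{4/3})$, with an absolute constant. Therefore
\[ \beta|F|=T\lesssim\frac N\alpha\,|F|\Big(\frac{|F|}{\alpha^2}\Big)^{1/3}, \]
that is, $|F|\gtrsim\alpha^2\Lambda^3$. It follows that
\[ \delta NX=\beta|F|\gtrsim\alpha^2\beta\Lambda^3=\alpha N\Lambda^4\ge N\Lambda^5=\delta^{10}N^6.\qedhere \]
\end{proof}

\subsection{Proof of Propositions~\ref{pro:critical} and \ref{pro:higher}}

Each claim has the form $\|A_N\|_{p\to q}\lesssim N^{-a+\eps}$, with $1<p<q<\infty$ and $0<a<1$. We first observe that it suffices to prove the restricted weak-type bound
\begin{equation}\label{eq:restricted}
\langle A_N\one_E,\one_F\rangle\lesssim N^{-a+\eps}|E|^{1/p}|F|^{1/q'}.
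\end{equation}
Indeed, by \eqref{eq:trivial}, \eqref{eq:restricted} and the Marcinkiewicz theorem \cite[Chapter~V, Theorem~3.15]{SWe}, $A_N$ has norm $\lesssim N^{-a+\eps}$ at every point $z$ of the open segment from $(1/p,1/q)$ to $(1,0)$. The point $(1/p,1/q)$ lies between $z$ and a point of the diagonal. The Riesz--Thorin theorem then gives $\|A_N\|_{p\to q}\lesssim N^{\vartheta(-a+\eps)}$, where $\vartheta\to1$ as $z\to(1/p,1/q)$.

When $q=p'$, $1/p-1/p'=1/r$ and $a=\sigma/r$, inequality \eqref{eq:restricted} is equivalent to
\begin{equation}\label{eq:goal}
X\gtrsim\delta^rN^{\sigma-\eps}.
\end{equation}
We need \eqref{eq:goal} with $(r,\sigma)=(2D-1,D)$ for Proposition~\ref{pro:critical}, with $(6,7/2)$ for the first bound in \eqref{eq:quartic}, and with $(r_0(k)+d-1,D)$ for \eqref{eq:monomial}. In all three cases $r\ge2\sigma-1$. For the second bound in \eqref{eq:quartic}, we need instead
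\begin{equation}\label{eq:goal2}
|F|\gtrsim\delta^8N^{4-\eps}.
\end{equation}

Let $C_0$ be a large constant depending on $\gamma$. If $\delta^2N\le C_0$, then \eqref{eq:goal2} is trivial. Also, $T\le kX^2$ gives
\[ X\gtrsim\delta N\gtrsim\delta N(\delta^2N)^{(r-1)/2}\ge\delta^rN^\sigma, \]
which is \eqref{eq:goal}. So assume that $\delta^2N>C_0$. Choose $n_0\ge0$ so that $\gamma(\,\cdot+n_0)$ is normalized, taking $n_0=0$ for monomial curves. Passing to this curve lowers $T$ by at most $n_0X$, and hence lowers $\delta$ by at most $n_0/N\le\delta/2$. We may therefore assume that $\gamma$ is normalized and that $\delta^2N\ge100$.

For type $(2,3)$, \eqref{eq:goal} is Lemma~\ref{lem:partition}. For the types $(k)$ and $(1,k)$, we apply Lemma~\ref{lem:davenport} to the sets $E',F'$ of Lemma~\ref{lem:fibres} and obtain
\begin{equation}\label{eq:levels}
X\gtrsim(\delta N)^{d-1}\delta^{2^{l-1}}N^{l-\eps}\qquad(3\le l\le k).
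\end{equation}
With $l=k$, the right side is $\delta^4N^{3-\eps}$ for type $(3)$, $\delta^5N^{4-\eps}$ for type $(1,3)$, and $\delta^9N^{5-\eps}$ for type $(1,4)$. Since $\delta\le1$, each of these is at least $\delta^{2D-1}N^{D-\eps}$. This proves Proposition~\ref{pro:critical}.

If $d=1$ and $k\ge4$, the geometric mean of the cases $l=3$ and $l=4$ of \eqref{eq:levels} is $X\gtrsim\delta^6N^{7/2-\eps}$. Inequality \eqref{eq:goal2} is Lemma~\ref{lem:davenport} with $l=4$. This proves \eqref{eq:quartic}.

Finally, let $\gamma(n)=n^k$ or $(n,n^k)$, and write $Y'=Y(E',F')$. By Lemma~\ref{lem:fibres}, it suffices to show that $Y'\gtrsim\delta^{r_0(k)}N^{k-\eps}$. By Lemma~\ref{lem:vinogradov}, either $Y'\gtrsim\delta^{2k}N^{k-\eps}$ or $Y'\gtrsim\delta^{k^2+k}N^{k+1-\eps}$. The first bound is enough, because $r_0(k)\ge2k$. In the second case, let $l$ attain the minimum in \eqref{eq:r0}. Together with Lemma~\ref{lem:davenport}, we get
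\[ (Y')^{k-l+1}\gtrsim\big(\delta^{k^2+k}N^{k+1-\eps}\big)^{k-l}\,\delta^{2^{l-1}}N^{l-\eps}=\big(\delta^{r_0(k)}N^{k-\eps}\big)^{k-l+1}. \]
This proves \eqref{eq:monomial}. \qed

\section{Major Arc Analysis}\label{sec:major}

In this section $\gamma$ may have any type with $k\ge3$. With the convention $\widehat f(\boldsymbol\theta)=\sum_xf(x)e(\boldsymbol\theta\cdot x)$, the multiplier of $A_N$ is $N^{-1}S(\boldsymbol\theta)$, where
\[ S(\boldsymbol\theta):=\sum_{n\in[N]}e(\boldsymbol\theta\cdot\gamma(n)),\qquad\boldsymbol\theta\in\T^d. \]
We follow a standard scheme (compare \cite[\S2]{ACHK} and \cite{DDL}). The major arcs are estimated without loss, and on the minor arcs the factor $N^\eps$ is absorbed by a power saving in $\ell^2$.

\begin{lemma}\label{lem:arcs}
There are a constant $c>0$ and sets $\mathfrak N=\mathfrak N(N)\subseteq\T^d$ such that $S(\boldsymbol\theta)\lesssim N^{1-c}$ for $\boldsymbol\theta\notin\mathfrak N$, and
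\begin{equation}\label{eq:moment}
\int_{\mathfrak N}|S(\boldsymbol\theta)|^s\,d\boldsymbol\theta\lesssim N^{s-D}\qquad\text{for every }s>kd+1.
\end{equation}
\end{lemma}

\begin{proof}
Write $\boldsymbol\theta\cdot\gamma(t)=\sum_{i=0}^kL_i(\boldsymbol\theta)t^i$. The linear form $L_i$ has integer coefficients and involves only those $\theta_j$ with $k_j\ge i$. The system $L_{k_1},\dots,L_{k_d}$ is triangular and nonsingular. Let $B$ be the absolute value of its determinant, so that $B\theta_j$ is an integer combination of the $L_{k_i}(\boldsymbol\theta)$ with $i\ge j$. Put $W=N^{1/3}$, and let $\mathfrak N$ be the union of the boxes
\[ \big\{\mathbf a/m+\boldsymbol\eta:|\eta_j|\le WN^{-k_j}\text{ for all }j\big\},\qquad m\le W,\quad\mathbf a\in[m]^d,\quad\gcd(\mathbf a,m)=1. \]

Suppose that $|S(\boldsymbol\theta)|\ge\tau N$ with $0<\tau<1/2$. By Weyl's inequality, in the form of \cite[Proposition~4.3]{GT}, there is a positive integer $m\lesssim\tau^{-C}$ such that $mL_i(\boldsymbol\theta)$ is within $O(\tau^{-C}N^{-i})$ of an integer for $1\le i\le k$. Here $C$ depends only on $k$. Then $Bm\theta_j$ is within $O(\tau^{-C}N^{-k_j})$ of an integer for each $j$. If $\tau=N^{-c}$ with $c=1/(4C)$ and $N$ is large, it follows that $\boldsymbol\theta\in\mathfrak N$. This proves the first claim.

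Define
\[ G(m;\mathbf a):=\frac1m\sum_{n\in[m]}e\big(\mathbf a\cdot\gamma(n)/m\big),\qquad v(\boldsymbol\eta):=\int_0^Ne(\boldsymbol\eta\cdot\gamma(t))\,dt. \]
When $\gcd(\mathbf a,m)=1$, the number $\gcd(m,L_1(\mathbf a),\dots,L_k(\mathbf a))$ divides $B$. Theorems~7.1 and 7.3 of Vaughan \cite{Vaughan} therefore give
\begin{equation}\label{eq:classical}
G(m;\mathbf a)\lesssim m^{-1/k+\eps},\qquad v(\boldsymbol\eta)\lesssim N\Big(1+\sum_{j=1}^dN^{k_j}|L_{k_j}(\boldsymbol\eta)|\Big)^{-1/k}.
\end{equation}
On each box, Theorem~7.2 of \cite{Vaughan} gives $S(\mathbf a/m+\boldsymbol\eta)=G(m;\mathbf a)v(\boldsymbol\eta)+O(W^2)$. The boxes have total measure $O(W^{2d+1}N^{-D})$. The error term thus contributes $O(W^{2s+2d+1}N^{-D})$ to \eqref{eq:moment}, which is acceptable because $s\ge2d+1$. Since $s>kd$, the second bound in \eqref{eq:classical} gives $\int_{\mathbb R^d}|v|^s\lesssim N^{s-D}$. It remains to show that $\sum_m\psi(m)<\infty$, where
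\[ \psi(m):=\sum_{\substack{\mathbf a\in[m]^d\\ \gcd(\mathbf a,m)=1}}|G(m;\mathbf a)|^s. \]

The function $\psi$ is multiplicative, and \eqref{eq:classical} shows that $\sum_\nu\psi(\varpi^\nu)$ converges for each prime $\varpi$. Suppose that $\varpi>\max\{k,B\}$. Then $g=\mathbf a\cdot\gamma$ is nonconstant modulo $\varpi$, and Weil's bound gives $|G(\varpi;\mathbf a)|\le k\varpi^{-1/2}$. If $\nu\ge2$, the substitution $n\mapsto n+\varpi^{\nu-1}n'$ shows that only those $n$ with $\varpi\mid g'(n)$ contribute to $G(\varpi^\nu;\mathbf a)$. Hence $|G(\varpi^\nu;\mathbf a)|\le k/\varpi$. We use this bound for $2\le\nu\le k$ and \eqref{eq:classical} for $\nu>k$, and obtain
\[ \sum_{\nu\ge1}\psi(\varpi^\nu)\lesssim\varpi^{d-s/2}+\varpi^{kd-s}+\sum_{\nu>k}\varpi^{\nu(d-s/k+\eps)}. \]
Since $s>kd+1\ge2d+2$, the right side is $O(\varpi^{-1-c'})$ for some $c'>0$, provided that $\eps$ is small. The Euler product of $\psi$ therefore converges.
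\end{proof}

\subsection*{Proof of Proposition~\ref{pro:removal}}

Write $A_N=A_N'+A_N''$, where $A_N'$ has multiplier $N^{-1}S\one_{\mathfrak N}$. For $0\le t\le1$, let $\|\cdot\|_{(t)}$ denote the operator norm at the point
\[ (1/p,1/q)=(1-t)(1/2,1/2)+t(1/p_0,1/q_0). \]
At this point $p\le2\le q$ and $1/p-1/q=t/r$. If $0<t<1$, then $r/t>kd+1$. The Hausdorff--Young and H\"older inequalities, together with \eqref{eq:moment}, give
\begin{equation}\label{eq:majorop}
\|A_N'\|_{(t)}\le N^{-1}\|S\|_{L^{r/t}(\mathfrak N)}\lesssim N^{-Dt/r}.
\end{equation}

Fix $t\in(0,1)$ and choose $t'\in(t,1)$. Interpolating the hypothesis with \eqref{eq:trivial}, we get $\|A_N\|_{(t')}\lesssim N^{-Dt'/r+\eps}$. By \eqref{eq:majorop}, the same bound holds for $\|A_N''\|_{(t')}$. On the other hand, Lemma~\ref{lem:arcs} gives $\|A_N''\|_{(0)}\lesssim N^{-c}$. Hence
\[ \|A_N''\|_{(t)}\lesssim N^{-Dt/r-c(1-t/t')+\eps}\lesssim N^{-Dt/r} \]
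once $\eps$ is small enough. Together with \eqref{eq:majorop}, this proves \eqref{eq:sharp} on the open segment from $(1/2,1/2)$ to $(1/p_0,1/q_0)$. Interpolation with \eqref{eq:trivial} extends it to the interior of the triangle. \qed

\section{Summation over the Scales}\label{sec:sum}

It remains to prove Proposition~\ref{pro:sum}. The argument is Bourgain's summation device \cite{B85}, whose relevance to \eqref{eq:I} was pointed out by Kim \cite{Kim}.

\subsection*{Proof of Proposition~\ref{pro:sum}}

Let $\Sigma$ be the set of points of $\Omega$ with $D(1/p-1/q)=1-\lambda$, and fix one of them. Choose $\eta>0$ so small that both points $(1/p\pm\eta,1/q)$ lie in $\Omega$. For every finite nonempty set $E$, inequality \eqref{eq:sharp} at these two points gives
\[ N^{1-\lambda}\|A_N\one_E\|_{\ell^q}\lesssim|E|^{1/p}\min\Big\{\frac{|E|}{N^D},\frac{N^D}{|E|}\Big\}^\eta. \]
The sum of the last factor over $N=2^j$ is bounded independently of $E$. By \eqref{eq:dyadic},
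\[ \|I_\lambda\one_E\|_{\ell^q}\lesssim|E|^{1/p}. \]
Thus $I_\lambda$ is of restricted type at every point of $\Sigma$. The set $\Sigma$ is relatively open in a line of slope one, so each of its points lies strictly between two others, which differ in both coordinates. Since $p<q$, the Marcinkiewicz theorem shows that $I_\lambda$ is of strong type at every point of $\Sigma$. \qed

\end{document}
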